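\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand\bN{\mathbb{N}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\CP{\mathbb{CP}}
\newcommand\FF{\mathcal{F}}
\newcommand\LL{\mathcal{L}}
\newcommand\OO{\mathcal{O}}
\newcommand\UU{\mathcal{U}}
\newcommand\mm{\mathbf{m}}
\newcommand\ga{\mathrm{a}}
\newcommand\gb{\mathrm{b}}
\newcommand\gc{\mathrm{c}}
\newcommand\gd{\mathrm{d}}
\newcommand\gE{\mathrm{e}}
\DeclareMathOperator\ph{ph}
\DeclareMathOperator\Id{Id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Leaves of critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
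\keywords{foliation; realization of leaves; quasi-isometry; H\"older continuity; smoothability}
\subjclass[2020]{Primary: 57R30; Secondary: 37C85, 53C12, 57R20}

\begin{abstract}
Let $\alpha\ge1$ be a real number. We construct a leaf of a codimension one $C^\alpha$ foliation of a closed manifold which is not quasi-isometric to a leaf of any $C^\beta$ foliation of a closed manifold, for any $\beta>\alpha$ and in any codimension. For $\alpha>1$ we also construct a leaf which occurs in every class below $C^\alpha$ but not in class $C^\alpha$. A third example occurs in class $C^\infty$ but in no transversely analytic foliation. Each of these behaviors is shown by a continuum of pairwise non-homeomorphic leaves. As an application, we obtain minimal foliations which cannot be smoothed even by embedding them topologically into foliations of higher codimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
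\tableofcontents

\section{Introduction}
Let $\FF$ be a foliation of a closed manifold $M$. A Riemannian metric on $M$ restricts to a complete metric on each leaf, and another choice of metric changes distances in the leaf by a bounded factor. As is customary in foliation theory, we call two Riemannian manifolds \emph{quasi-isometric} if there is a bi-Lipschitz homeomorphism between them. Every leaf then has a well-defined quasi-isometry type. The \emph{realization problem}, which goes back to Sondow~\cite{Sondow} and Sullivan~\cite{Sullivan}, asks which manifolds and which quasi-isometry types occur as leaves.

For a real number $\alpha\ge1$, a map is $C^\alpha$ if it is $C^{\lfloor\alpha\rfloor}$ and its top derivatives are locally H\"older continuous with exponent $\alpha-\lfloor\alpha\rfloor$. A foliation is \emph{transversely $C^\alpha$} if it has an atlas of $C^1$ foliation charts whose transverse coordinate changes are $C^\alpha$. Let $\LL^\alpha$ be the set of quasi-isometry types of leaves of transversely $C^\alpha$ foliations of closed manifolds. We stress that \emph{all codimensions are allowed}. Transversely smooth and transversely real analytic foliations define sets $\LL^\infty$ and $\LL^{\mathrm{an}}$ in the same way. We are concerned with whether the answer to the realization problem depends on the regularity.

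\begin{que}\label{que:main}
Is the inclusion $\LL^\beta\subseteq\LL^\alpha$ strict for $1\le\alpha<\beta\le\infty$? Is the inclusion $\LL^{\mathrm{an}}\subseteq\LL^\infty$ strict?
\end{que}

The first restrictions on the geometry of leaves, due to Phillips--Sullivan~\cite{PS} and Januszkiewicz~\cite{Jan}, involve the topology of the ambient manifold. Attie--Hurder~\cite{AH} and Zeghib~\cite{Zeghib} found manifolds of bounded geometry which do not belong to $\LL^1$. Their obstruction is an entropy. It uses only that holonomy is Lipschitz, so it treats all the classes $\LL^\alpha$ alike. If one asks for no transverse structure at all, then every connected manifold of bounded geometry is a leaf of a compact lamination, by \'Alvarez L\'opez and Barral Lij\'o~\cite{AB}.

More is known in codimension one. Every open surface is a leaf~\cite{CC87}, while there are topological non-leaves in higher dimensions~\cite{Ghys,INTT} and many Riemannian non-leaves~\cite{Schweitzer}. The result closest to Question~\ref{que:main} is that of Meni\~no Cot\'on~\cite{Menino}. For each $r<2$, he constructs a $5$--manifold which is a leaf of a codimension one $C^r$ foliation, but is not homeomorphic to a leaf of a codimension one $C^2$ foliation. These manifolds are homeomorphic to leaves of $C^\infty$ foliations of codimension two. As far as we know, no two of the sets $\LL^\alpha$ had been distinguished. Even in codimension one, we know of no earlier leaf which separates two finite regularities beyond $C^2$.

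\subsection{Summary of results}
We answer Question~\ref{que:main} in full.

\begin{mainthm}
Each of the sets
\[
\LL^\alpha\setminus\bigcup_{\beta>\alpha}\LL^\beta\quad(1\le\alpha<\infty),\qquad
\bigcap_{1\le\beta<\alpha}\LL^\beta\setminus\LL^\alpha\quad(1<\alpha<\infty),
\]
as well as the set $\LL^\infty\setminus\LL^{\mathrm{an}}$, contains a continuum of pairwise non-homeomorphic manifolds. These are realized, in the indicated regularity, as leaves of minimal codimension one foliations of one fixed closed manifold.
\end{mainthm}

All of the examples belong to one explicit family. A sequence of positive integers $\mm=(m_n)_{n\ge1}$ is \emph{admissible} if $m_{n+1}\ge m_n+n+2$ for all $n$. A set $S\subseteq\bN=\{1,2,\ldots\}$ is \emph{universal} if every finite word in $0$ and $1$ appears as a block in its indicator sequence. A \emph{uniform homeomorphism} is a uniformly continuous homeomorphism with a uniformly continuous inverse; quasi-isometries are examples. A leaf is \emph{relatively compact} if its closure in the ambient manifold is compact. Ambient manifolds have no boundary.

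\begin{thm}\label{thm:family}
There is a closed $37$--manifold $B$ with the following property. For each admissible $\mm$ and each universal $S$, there is a minimal codimension one foliation $\FF(\mm,S)$ of $B\times S^1$, with a leaf $L=L(\mm,S)$, such that the following hold.
\begin{enumerate}[(i)]
\item\label{p:reg} If $\alpha\ge1$ and $m_{n+1}\ge\alpha m_n+n$ for all large $n$, then $\FF(\mm,S)$ is of class $C^\alpha$.
\item\label{p:obs} If $\beta>1$ and $L$ is uniformly homeomorphic to a relatively compact leaf of a transversely $C^\beta$ foliation, then
\[\liminf_{n\to\infty} m_n/\beta^n>0.\]
\item\label{p:an} The manifold $L$ is not uniformly homeomorphic to a relatively compact leaf of a transversely analytic foliation.
\item\label{p:count} For fixed $\mm$, each homeomorphism type is assumed by $L(\mm,S)$ for at most countably many $S$.
\end{enumerate}
\end{thm}

The \emph{critical regularity} of $L\in\LL^1$ is $\sup\{\alpha\mid L\in\LL^\alpha\}$. By the Main Theorem it takes every value in $[1,\infty]$, and for each value in $(1,\infty)$ the supremum may or may not be attained.

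A \emph{foliated embedding} is a continuous injection between foliated manifolds which carries each leaf onto a leaf.

\begin{cor}\label{cor:embed}
For each real $\alpha\ge1$, there is a minimal codimension one $C^\alpha$ foliation of a closed manifold which has no foliated embedding into a transversely $C^\beta$ foliation, for any $\beta>\alpha$ and in any codimension.
\end{cor}

\subsection{Notes and references}
\subsubsection{Critical regularity of groups}
Our starting point is the work of Kim and Koberda~\cite{KK}, who construct finitely generated groups of $C^\alpha$ diffeomorphisms of a compact one--manifold with no smoother faithful action on it. Their idea is that a diffeomorphism with several fixed points in a short interval must move that interval slowly, at a rate dictated by its regularity. They build generators from infinitely many bumps moving at the critical rate, and show that a smoother action falls behind. We use the same idea. See~\cite{MW} for another proof of their theorem, and~\cite{EN} for groups acting on spheres.

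A leaf carries much less information than a group action. A second foliation with the same leaf need not satisfy the relations of the group away from that leaf. Its transversals have no order and no prescribed dimension, and points which are transversely close in the first foliation need not be close in the second.

\subsubsection{Unsmoothable foliations}
Codimension one foliations which are not homeomorphic to smoother ones were found by Tsuboi~\cite{Tsuboi} and Cantwell--Conlon~\cite{CC88} for integer regularities, and in~\cite{KK} for real ones. Corollary~\ref{cor:embed} removes the restriction on the codimension of the target. The embedding problem for laminations is studied in~\cite{CH,Hurder}. In particular, Hurder~\cite{Hurder} gives minimal laminations which embed into no $C^1$ foliation.

\subsubsection{Other borrowed ideas}
Marking a leaf by Pontryagin classes, moving the marks by Reeb stability, and counting patterns against the size of a transversal all come from Attie and Hurder~\cite{AH}. Here the marks record a labelled graph, and the count only supplies the first step of an induction.

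\subsubsection{Scope}
We have not tried to minimize the dimension $37$. The proof uses the topology of the leaf, and it does not apply to coarse quasi-isometries.

\subsection{Outline of the proof of Theorem~\ref{thm:family}}
Put $\ell_n=2^{-m_n}$. We suspend an action of a free group on $\bR\cup\{\infty\}$. One generator has a bump of width $\ell_n$ at each positive integer $n$, and moves the middle of this bump by $\ell_{n+1}$. We choose the base $B$ so that the Schreier graph of the orbit of $0$ can be read off locally from the corresponding leaf.

In any other foliation containing this leaf, the vertices of the graph acquire new transverse positions, and the generators are realized by holonomy. Let $\delta_n$ be, roughly, the new transverse distance between the vertices $n$ and $n+\ell_n$. Among the vertices $n+j\ell_n$ with $j$ bounded, the bump fixes all but one, and sends that one to $n+\ell_{n+1}$. An interpolation estimate then gives
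\[\delta_{n+1}\le A\,\delta_n^{\beta}.\]
A count of patterns shows that some $\delta_n$ is small, so $\log(1/\delta_n)$ grows at least like $\beta^n$. On the other hand, a word of length at most $2m_n$ carries our pair of vertices to a fixed pair, so $\log(1/\delta_n)=O(m_n)$. The codimension affects only the constants, and iterating the estimate makes the constants irrelevant.

\subsection{Outline of the paper}
Section~\ref{sec:analytic} contains the interpolation estimate and the group action. Section~\ref{sec:marked} constructs $B$. In Section~\ref{sec:charts} we extract transverse coordinates from an arbitrary realization of a cover of $B$ as a leaf. Section~\ref{sec:cascade} proves the estimates on $\delta_n$, and Section~\ref{sec:proof} deduces the results stated above.

\section{Displacement and regularity}\label{sec:analytic}
\subsection{An interpolation estimate}
In dimension one, Rolle's Theorem bounds the displacement of a map with many fixed points in a short interval~\cite[Section 2]{KK}. In higher dimensions the fixed points may all lie on a hypersurface. The bound survives if we are allowed to choose which point is moved.

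\begin{lem}\label{lem:interp}
Let $q\in\bN$ and $\beta>1$. There are $J\in\bN$ and $A_0>0$ with the following property. Given points $y_1,\ldots,y_J$ in a closed ball $D\subseteq\bR^q$ of radius $r$, there is an index $i$ such that every $C^\beta$ map $u\colon D\to\bR^q$ with $u(y_j)=0$ for all $j\ne i$ satisfies
\[|u(y_i)|\le A_0\|u\|_{C^\beta}\,r^\beta.\]
\end{lem}
\begin{proof}
Let $k=\lceil\beta\rceil-1$, and let $J$ exceed the dimension of the space of real polynomials of degree at most $k$ on $\bR^q$. There are numbers $c_j$, not all zero, such that $\sum_jc_jP(y_j)=0$ for all such polynomials $P$. Choose $i$ with $|c_i|$ maximal. Write $u=P+R$, where $P$ is the Taylor polynomial of degree $k$ at the center of $D$. Then
\[c_iu(y_i)=\sum_jc_ju(y_j)=\sum_jc_jR(y_j).\]
Hence $|u(y_i)|\le J\sup_D|R|$, and Taylor's Theorem gives the conclusion.
\end{proof}

\subsection{An action of prescribed regularity}\label{ss:action}
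Throughout the paper, $G$ is the free group on
\[\Sigma=\{\ga,\gb,\gc,\gd,\gE\}.\]
Fix an admissible sequence $\mm$ and a universal set $S$, and put $\ell_n=2^{-m_n}$. Note that $m_n\ge n$ and $\ell_{n+1}/\ell_n\le2^{-n-2}$. Choose a smooth function $\chi\colon\bR\to[0,1]$ supported in $(-1/2,1/2)$, equal to $1$ on $[-1/4,1/4]$, and with $|\chi'|\le5$. We let $G$ act on $S^1=\bR\cup\{\infty\}$ by
\begin{align*}
\ga(\xi)&=2\xi, &
\gc(\xi)&=\xi+\sum_{n\in\bN}\ell_{n+1}\,\chi\Big(\frac{\xi-n}{\ell_n}\Big),\\
\gb(\xi)&=\xi+1, &
\gd(\xi)&=\xi+\sum_{n\in S}\ell_{n+1}\,\chi\Big(\frac{\xi-n}{\ell_n}\Big).
\end{align*}
The generator $\gE$ acts as an elliptic M\"obius map of infinite order. Its only role is to make the action minimal. The bumps have disjoint supports and slopes at most $5/8$, so $\gc$ and $\gd$ are smooth diffeomorphisms of $\bR$.

\begin{lem}\label{lem:regular}
If $\alpha\ge1$ and $m_{n+1}\ge\alpha m_n+n$ for all large $n$, then $G$ acts on $S^1$ by $C^\alpha$ diffeomorphisms.
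\end{lem}
\begin{proof}
We need only examine $\gc$ and $\gd$ at $\infty$. In the coordinate $x=-1/\xi$, each of them is the identity plus a sum of some of the functions
\[
u_n(x)=\frac1\xi-\frac1{\xi+\ell_{n+1}\chi((\xi-n)/\ell_n)}.
\]
The $r$-th derivative of $u_n$ with respect to $\xi$ is $O(\ell_{n+1}\ell_n^{-r})$. On the support of $u_n$ we have $d^j\xi/dx^j=O(n^{2j})$ for $j\ge1$. So the $r$-th derivative with respect to $x$ is $O(n^{2r}\ell_{n+1}\ell_n^{-r})$. Interpolating between $r=\lfloor\alpha\rfloor$ and $r=\lfloor\alpha\rfloor+1$, we get
\[\|u_n\|_{C^\alpha}=O\big(n^{2\alpha+2}\ell_{n+1}\ell_n^{-\alpha}\big)=O\big(n^{2\alpha+2}2^{-n}\big).\]
Both sums therefore converge in $C^\alpha$, and their derivatives vanish at $x=0$.
\end{proof}

\section{Marked manifolds}\label{sec:marked}
We now build a closed manifold with fundamental group $G$ whose covers remember their Schreier graphs.

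\subsection{A graph of spaces}
Let $V=\CP^3$, let $S^2=\CP^1\subseteq V$, and fix a base point $o\in S^2$. Form a complex $E$ from $V\times V$ by attaching one cylinder $V\times[0,1]$ along $V\times\{o\}$ and another along $\{o\}\times V$. Let $\iota_0,\iota_1\colon V\to E$ be the free ends of these cylinders. Then $E$ is simply connected, and
\[H^*(E;\bZ)=\bZ[t_0,t_1]/(t_0^4,t_1^4),\]
where $t_0,t_1\in H^2$ are dual to the spheres $\iota_0(S^2),\iota_1(S^2)$.

For a transitive $G$--set $\OO$, define a complex $K_\OO$ as follows. Take a copy $V_p$ of $V$ for each $p\in\OO$, and a copy $E_{p,s}$ of $E$ for each $(p,s)\in\OO\times\Sigma$. Glue the end $\iota_0$ of $E_{p,s}$ to $V_p$, and the end $\iota_1$ to $V_{sp}$. When $\OO$ is a point, we get a finite $12$--dimensional complex $K$ with $\pi_1(K)=G$. In general $K_\OO$ is a cover of $K$, and $K_G$ is the universal cover.

The pieces $V$ and $E$ have no homology in odd degrees. By the Mayer--Vietoris sequence, a cohomology class of even degree on a union of pieces amounts to a compatible family of classes on the pieces. Likewise, $H_2(K_G;\bZ)$ is freely generated by the spheres $S^2\subseteq V_g$ for $g\in G$. We denote the dual classes by $x_g\in H^2(K_G;\bZ)$.

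Fix a bijection $\nu\colon\Sigma\to\{1,\ldots,5\}$. Let $\theta_1\in H^4(K;\bQ)$ and $\theta_2\in H^8(K;\bQ)$ be the classes whose restrictions to the copy of $E$ labelled $s$ are $t_0^2+t_1^2$ and $\nu(s)t_0^3t_1$, respectively. Checking piece by piece, we see that on every finite union of pieces of $K_G$ they pull back to
\begin{equation}\label{eq:theta}
\sum_{g\in G}x_g^2\qquad\text{and}\qquad\sum_{g\in G,\ s\in\Sigma}\nu(s)\,x_g^3\,x_{sg}.
\end{equation}

\subsection{The base manifold}
We write $\ph_i$ for the component of degree $4i$ of the Pontryagin character. It is a polynomial in the rational Pontryagin classes. We use two classical facts. First, the Pontryagin character gives an isomorphism $KO(K)\otimes\bQ\cong\bigoplus_iH^{4i}(K;\bQ)$, as it does for every finite complex. The second is the following.

\begin{thm}[Novikov~\cite{Novikov}; see also~\cite{KS}]\label{thm:novikov}
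A homeomorphism between differentiable manifolds, compact or not, preserves the rational Pontryagin classes of their tangent bundles.
\end{thm}

\begin{lem}\label{lem:base}
There are a closed smooth $37$--manifold $B$, an integer $c>0$, and maps $j\colon K\to B$ and $r\colon B\to K$ such that $r\circ j=\Id$, the map $r$ induces isomorphisms on $\pi_1$ and $\pi_2$, and
\[\ph_i(TB)=c\,r^*\theta_i\qquad(i=1,2).\]
\end{lem}
\begin{proof}
For some $c>0$ there is a real vector bundle $\zeta$ on $K$ with $\ph_i(\zeta)=c\,\theta_i$ for $i=1,2$. Since $\dim K=12$, we may take $\zeta$ of rank $13$, and then it has a unit section. Embed $K$ in $\bR^{25}$, and extend $\zeta$ over a smooth regular neighborhood. Let $W$ be the disk bundle of the extension, with its corners rounded, and put $B=\partial W$.

The unit section defines $j$, and the deformation retraction $W\to K$ defines $r$. The bundle $TB$ is stably isomorphic to $r^*\zeta$. Finally, $W$ is a regular neighborhood of $K$, which has codimension $26$ in it. By general position, the inclusion $B\to W$ induces isomorphisms on $\pi_0$, $\pi_1$ and $\pi_2$.
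\end{proof}

Fix a Riemannian metric on $B$. Let $L_\OO$ be the Riemannian cover of $B$ corresponding to $\OO$. The map $j$ lifts to $K_\OO\to L_\OO$. Restricting this lift to $S^2\subseteq V_p$ and to $E_{p,s}$, we obtain maps
\[\sigma_p\colon S^2\to L_\OO,\qquad e_{p,s}\colon E\to L_\OO.\]

\subsection{Recognizing vertices and edges}
\begin{defn}
A map $S^2\to L_\OO$ \emph{represents} $p\in\OO$ if it is freely homotopic either to $\sigma_p$ or to its \emph{reverse}, which is the composition of $\sigma_p$ with a fixed reflection of $S^2$ that fixes $o$. For $s\in\Sigma$, a map $u\colon E\to L_\OO$ is an \emph{$s$--edge} if
\[u^*\ph_1(TL_\OO)=c\,(t_0^2+t_1^2),\qquad u^*\ph_2(TL_\OO)=c\,\nu(s)\,t_0^3t_1.\]
The restrictions of $u\iota_0$ and $u\iota_1$ to $S^2$ are the \emph{initial} and \emph{terminal spheres} of $u$.
\end{defn}

For example, $e_{p,s}$ is an $s$--edge with initial sphere $\sigma_p$ and terminal sphere $\sigma_{sp}$. A sphere represents at most one point of $\OO$. Indeed, free homotopy classes of spheres in $L_\OO$ are the orbits of the deck group of $K_G\to K_\OO$ on $\pi_2(L_\OO)=H_2(K_G;\bZ)$. This group permutes our basis, and its orbits on the basis correspond to the points of $\OO$.

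\begin{lem}[Recognition Lemma]\label{lem:recog}
If $u$ is an $s$--edge, then for some $p\in\OO$ its initial sphere represents $p$ and its terminal sphere represents $sp$.
\end{lem}
\begin{proof}
Lift $u$ to the universal cover $L_G$, and compose with the lift of $r$ to get $\tilde u\colon E\to K_G$. Write $\tilde u^*x_g=a_gt_0+b_gt_1$. The coefficients are integers, and only finitely many are nonzero. By~\eqref{eq:theta}, the condition on $\ph_1$ says that
\[\sum_ga_g^2=1,\qquad\sum_gb_g^2=1,\qquad\sum_ga_gb_g=0.\]
So there are $g\ne g'$ with $\tilde u^*x_g=\pm t_0$ and $\tilde u^*x_{g'}=\pm t_1$, and all the other classes pull back to zero.

The second sum in~\eqref{eq:theta} now pulls back to $\pm\nu(s')t_0^3t_1$ if $g'=s'g$ with $s'\in\Sigma$, to $\pm\nu(s')t_1^3t_0$ if $g=s'g'$ with $s'\in\Sigma$, and to zero otherwise. The condition on $\ph_2$ forces $g'=sg$. By the Hurewicz Theorem, the two spheres of the lifted map represent $g$ and $sg$ in $L_G$. We take $p$ to be the image of $g$ in $\OO$.
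\end{proof}

\section{Transverse charts along a leaf}\label{sec:charts}
In this section $\OO$ is any transitive $G$--set. We assume that $L_\OO$ is uniformly homeomorphic to a relatively compact leaf $L$ of a transversely $C^\beta$ foliation $(M,\FF)$ of codimension $q$, where $\beta>1$. We identify $L_\OO$ with $L$. Continuity and equicontinuity of maps into $L$ refer to the leaf metric, or equivalently to the metric of $L_\OO$. The distance in $M$ is written $d_M$.

\subsection{Moving a complex to a nearby plaque}
Cover the closure of $L$ by finitely many foliation charts forming a regular cover~\cite{CaCo}. Thus each chart is relatively compact in a larger one, and a plaque meets at most one plaque of any other chart. We denote a chart by its transverse coordinate $\tau$, which takes values in $\bR^q$. There are finitely many transverse coordinate changes, and they have uniformly bounded $C^\beta$ norms on balls in their domains. Choose $\lambda>0$ so that the $d_M$--ball of radius $3\lambda$ about any point of $L$ lies in some chart. A chart is \emph{adapted} to $x\in L$ if it contains the $d_M$--ball of radius $2\lambda$ about $x$.

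Let $P$ be a finite complex with a base point $o$, let $u\colon P\to L$ be continuous, and let $\tau$ be adapted to $u(o)$. An \emph{$\eta$--displacement of $u$ to $y\in\bR^q$} is a continuous map $u'\colon P\to L$ such that
\[\tau(u'(o))=y\qquad\text{and}\qquad\sup_Pd_M(u,u')<\eta.\]
We need a uniform version of the usual argument for Reeb stability.

\begin{lem}\label{lem:displace}
Let $P$ be simply connected, and let $\UU$ be an equicontinuous family of maps $P\to L$. For every sufficiently small $\eta>0$ there is $\epsilon>0$ such that the following hold. Let $u\in\UU$, let $\tau$ be adapted to $u(o)$, and let $D$ be the $\epsilon$--ball about $\tau(u(o))$.
\begin{enumerate}
\item For each $y\in D$ whose plaque lies in $L$, there is an $\eta$--displacement of $u$ to $y$. These can be chosen to form an equicontinuous family as $u$ and $y$ vary.
\item Two $\eta$--displacements of $u$ to the same $y\in D$ are homotopic in $L$. Each of them is homotopic to $u$ in $M$.
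\item Let $z\in P$, and let $\tau'$ be adapted to $u(z)$. There is a composition $h$ of a uniformly bounded number of coordinate changes, defined on $D$, such that $\tau'(u'(z))=h(y)$ for every $\eta$--displacement $u'$ of $u$ to a point $y\in D$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a triangulation of $P$, with $o$ as a vertex, so fine that every $u\in\UU$ sends each closed star to a set of leaf diameter less than $\lambda$. Given $u$, choose a chart $\tau_v$ adapted to $u(v)$ for each vertex $v$, with $\tau_o=\tau$. The coordinate changes along the edges satisfy the cocycle identity around each triangle, on balls of a uniform radius. The triangulation is fixed and $P$ is simply connected. Hence, for a uniform $\epsilon$, composition along edge paths defines maps $h_v$ on $D$ which are compatible with the coordinate changes, with $h_o=\Id$.

Exponentiate a smooth plane field transverse to $\FF$ to obtain a small transverse disk $N_x$ through each point $x$ of the closure of $L$. For $z$ in the star of $v$, let $u'(z)$ be the point of $N_{u(z)}$ at which $\tau_v=h_v(y)$. For small $\epsilon$ this is well defined and proves (1).

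Now let $\eta<\lambda$, and let $u'$ be any $\eta$--displacement to $y$. It maps the star of $v$ into the chart $\tau_v$, and hence into a single plaque. By induction along edges, this is the plaque $\tau_v=h_v(y)$. Part (3) follows. Two displacements to $y$ are thus pointwise $2\eta$--close on common plaques. For small $\eta$ they are close in $L_\OO$, and so they are homotopic along short geodesics of $L_\OO$. Short geodesics of $M$ give the other homotopy in (2).
\end{proof}

\subsection{Charts on the orbit}
Suppose we have sets $Z_p\subseteq\bR^q$ and maps $\pi_p\colon Z_p\to\OO$ for $p\in\OO$. We say that $y\in Z_p$ \emph{lies over} $\pi_p(y)$. A map $h$ defined on a ball $D\subseteq\bR^q$ \emph{covers $w\in G$ from $p$ to $p'$} if $h(Z_p\cap D)\subseteq Z_{p'}$ and
\[\pi_{p'}(h(y))=w\,\pi_p(y)\qquad\text{for all }y\in Z_p\cap D.\]
The next proposition contains everything that we will use about $\FF$.

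\begin{prop}\label{prop:charts}
There are uniformly bounded sets $Z_p\subseteq\bR^q$, maps $\pi_p\colon Z_p\to\OO$, points $z_p\in Z_p$ lying over $p$, and constants $\epsilon>0$, $\Lambda\ge1$ and $F\in\bN$ with the following properties.
\begin{enumerate}[(A)]
\item\label{c:finite} Each fiber of each $\pi_p$ has at most $F$ points.
\item\label{c:move} Let $y\in Z_p$ and $s\in\Sigma^{\pm1}\cup\{1\}$, and put $p'=s\,\pi_p(y)$. There is a $\Lambda$--Lipschitz map $h$ on the $\epsilon$--ball about $y$, of $C^\beta$ norm at most $\Lambda$, which covers $s$ from $p$ to $p'$ and satisfies $h(y)=z_{p'}$. All of these maps are restrictions of finitely many diffeomorphisms between open subsets of $\bR^q$, which are analytic if $\FF$ is transversely analytic.
\item\label{c:crowd} If $k$ is large, then any $k$ distinct points of $\OO$ include two points $p\ne p'$ such that some $y\in Z_p$ over $p'$ satisfies $|y-z_p|\le\Lambda k^{-1/\dim M}$.
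\end{enumerate}
\end{prop}
\begin{proof}
The families $\{\sigma_p\}$ and $\{e_{p,s}\}$ consist of lifts of finitely many maps into $B$, so they are equicontinuous. Choose a chart $\tau_p$ containing the $3\lambda$--ball about $\sigma_p(o)$, and put $z_p=\tau_p(\sigma_p(o))$. Fix $\eta<\lambda$ small enough for Lemma~\ref{lem:displace} to apply to these families, with either $\iota_0(o)$ or $\iota_1(o)$ as the base point of $E$. Let $\epsilon_0$ be a radius furnished by that lemma for both $\eta$ and $\eta/2$. Define
\[Z_p=\{y\mid |y-z_p|<\epsilon_0\text{ and the plaque }\tau_p=y\text{ lies in }L\}.\]

\emph{Step 1: the maps $\pi_p$, and (\ref{c:move}) for $y=z_p$ and $s\neq1$.}
Let $y'\in Z_p$ and $s\in\Sigma$. Let $u$ be an $\eta/2$--displacement of $e_{p,s}$ to $y'$, based at $\iota_0(o)$. It is homotopic to $e_{p,s}$ in $M$, so the two maps pull back $T\FF$ to isomorphic bundles. By Theorem~\ref{thm:novikov}, the restriction of $\ph_i(T\FF)$ to $L$ is $\ph_i(TL_\OO)$. Hence $u$ is an $s$--edge.

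By Lemma~\ref{lem:recog}, the initial sphere of $u$ represents a point of $\OO$. This sphere is a displacement of $\sigma_p$ to $y'$. By Lemma~\ref{lem:displace} (2), every $\eta$--displacement of $\sigma_p$ to $y'$ represents the same point, which we call $\pi_p(y')$. Clearly $\pi_p(z_p)=p$.

The terminal sphere of $u$ represents $s\,\pi_p(y')$. It is an $\eta$--displacement of $\sigma_{sp}$ to $h(y')$, where $h$ is given by Lemma~\ref{lem:displace} (3) and satisfies $h(z_p)=z_{sp}$. On a ball of uniform radius about $z_p$ we have $|h-z_{sp}|<\epsilon_0$, and there $h$ covers $s$ from $p$ to $sp$. For $s^{-1}$, we argue in the same way with $e_{s^{-1}p,s}$ based at $\iota_1(o)$.

\emph{Step 2: uniform homotopies.}
For $y\in Z_p$, choose $\eta/2$--displacements $\sigma_p^y$ of $\sigma_p$ to $y$ which form an equicontinuous family. We claim that there is an equicontinuous family of homotopies $H_p^y\colon S^2\times[0,1]\to L$ from $\sigma_p^y$ to $\sigma_{\pi_p(y)}$ or its reverse.

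By the Arzel\`a--Ascoli Theorem, the projections of the maps $\sigma_p^y$ to $B$ form a precompact family. So there are finitely many of them to which all the others are joined by short geodesic homotopies. For each of these finitely many, fix a homotopy in $B$ to the common projection of the spheres $\sigma_{p}$, or to its reverse. Concatenate, and lift to $L$ starting from $\sigma_p^y$. The lift ends at some $\sigma_{p'}$ or its reverse. Since a sphere represents at most one point, we have $p'=\pi_p(y)$. This proves the claim.

\emph{Step 3: properties (\ref{c:finite}) and (\ref{c:move}).}
Put $p'=\pi_p(y)$. By Step 2, the plaque $\tau_p=y$ meets a leaf ball of uniform radius about $\sigma_{p'}(o)$. Such a ball meets a bounded number of plaques of a regular cover. This gives (\ref{c:finite}).

Apply Lemma~\ref{lem:displace} to the family $\{H_p^y\}$, with base point $(o,0)$ and with a precision smaller than $\eta/2$. The chart $\tau_p$ is adapted to $\sigma_p^y(o)$. For $y'\in Z_p$ in a ball of uniform radius about $y$, we obtain a homotopy in $L$ which starts at an $\eta$--displacement of $\sigma_p$ to $y'$. Up to reversal, it ends at an $\eta$--displacement of $\sigma_{p'}$ to $h(y')$. Here $h$ is given by part (3) of that lemma, and $h(y)=z_{p'}$. After shrinking the ball uniformly, we have $h(y')\in Z_{p'}$ and $\pi_{p'}(h(y'))=\pi_p(y')$.

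This is (\ref{c:move}) for $s=1$. The general case follows by composing with the maps from Step 1. Every map that we have used is a composition of boundedly many coordinate changes, which gives the remaining assertions of (\ref{c:move}).

\emph{Step 4: property (\ref{c:crowd}).}
As maps into $M$, the spheres $\sigma_p$ form a precompact family. Divide them into finitely many classes of diameter less than $\eta$. Among $k$ points of $\OO$, a definite proportion belong to one class. By a volume count in a compact part of $M$, two of these satisfy
\[d_M(\sigma_p(o),\sigma_{p'}(o))=O(k^{-1/\dim M}).\]
For large $k$, the point $y=\tau_p(\sigma_{p'}(o))$ belongs to $Z_p$, and $\sigma_{p'}$ is an $\eta$--displacement of $\sigma_p$ to $y$. So $y$ lies over $p'$, and $|y-z_p|=O(k^{-1/\dim M})$.
\end{proof}

\section{The Cascade Lemma}\label{sec:cascade}
We keep the assumptions of Section~\ref{sec:charts} and the notation of Proposition~\ref{prop:charts}. From now on, $\OO$ is the orbit of $0$ under the action of Section~\ref{ss:action}. It contains all dyadic rationals.

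\subsection{Transverse distance}
Let $w$ be a word of length $R\ge1$ in $\Sigma^{\pm1}$, let $y\in Z_p$, and put $p'=w\,\pi_p(y)$. Composing $R$ maps from (\ref{c:move}), we obtain an injective $\Lambda^R$--Lipschitz map on the ball of radius $\Lambda^{-R}\epsilon$ about $y$. It covers $w$ from $p$ to $p'$, and sends $y$ to $z_{p'}$. We call it a \emph{lift of $w$ at $y$}. For fixed $R$, the lifts have bounded $C^\beta$ norms and are restrictions of finitely many diffeomorphisms.

For $p,p'\in\OO$, define
\[\rho(p,p')=\min\{|y-z_p|\mid y\in Z_p\text{ lies over }p'\},\]
with $\min\varnothing=\infty$. The minimum exists by (\ref{c:finite}), and it is positive when $p\ne p'$. Using a lift of $w$ at $y$, we see that for $y,y'\in Z_p$,
\begin{equation}\label{eq:lip}
\Lambda^R|y-y'|<\epsilon\quad\Longrightarrow\quad
\rho\big(w\,\pi_p(y),\,w\,\pi_p(y')\big)\le\Lambda^R|y-y'|.
\end{equation}
Put $\kappa=F!$, and for $n\in\bN$ put
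\[\delta_n=\rho(n,\,n+\kappa\ell_n)\in(0,\infty].\]
The goal of this section is the following estimate. It plays the role of the Slow Progress Lemma in~\cite{KK}.

\begin{lem}[Cascade Lemma]\label{lem:cascade}
There are $c_1,c_2>0$ such that for all large $n$ we have
\[c_1\beta^n\le\log(1/\delta_n)\le c_2m_n.\]
\end{lem}

\subsection{Finding a close pair}
Nothing so far guarantees that any $\delta_n$ is finite. This is where we use the generator $\gd$.

\begin{lem}\label{lem:seed}
We have $\liminf_{n\to\infty}\delta_n=0$.
\end{lem}
\begin{proof}
Let $k$ be large. Every word is a suffix of arbitrarily long words, so it appears arbitrarily far out in the indicator sequence of $S$. Choose $2^k$ integers $p\ge k$ for which the blocks
\[\big(\mathbf 1_S(p),\ldots,\mathbf 1_S(p+k-1)\big)\]
are all different. By (\ref{c:crowd}), two of them satisfy $\rho(p,p')\le\Lambda\,2^{-k/\dim M}$. For some $0\le j<k$, exactly one of $p+j$ and $p'+j$ belongs to $S$. Call that one $n'$, and call the other $n$.

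As maps of the circle, $\gb^{2i}=\ga\gb^i\ga^{-1}$. Using binary expansion, we see that $\gb^j$ acts as a word of length $O(\log k)$. So~\eqref{eq:lip} gives
\[\rho(n,n')\le\epsilon_k,\qquad\text{where}\quad\epsilon_k=\Lambda^{O(\log k)}\,2^{-k/\dim M}\longrightarrow0.\]
Choose $y\in Z_n$ over $n'$ with $|y-z_n|\le\epsilon_k$, and let $h$ be a lift of $\gd^\kappa$ at $z_n$. Since $\gd$ fixes $n$, the map $h$ fixes $z_n$ and covers $\gd^\kappa$ from $n$ to $n$. Thus $|h(y)-y|=O(\epsilon_k)$. For large $k$, the point $h(y)$ lies over $\gd^\kappa(n')=n'+\kappa\ell_{n'+1}$. Applying~\eqref{eq:lip} to $y$ and $h(y)$ with $w=\gb$, we get $\delta_{n'+1}=O(\epsilon_k)$. Since $n'\ge k$, the lemma follows.
\end{proof}

\subsection{Passing to the next scale}
Consider the words
\[g=\gb\,\gc^\kappa\,\gb^{-1},\qquad w_i=g^{-i}\,\gc\,g^i\quad(i\ge1).\]
Given $n$ with $\delta_n<\infty$, choose $y'\in Z_n$ over $n+\kappa\ell_n$ with $|y'-z_n|=\delta_n$. Let $\gamma$ be a lift of $g^{-1}$ at $y'$, and let $f_i$ be a lift of $w_i$ at $z_n$. Whenever these make sense, we write
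\[y_j=\gamma^j(z_n),\qquad h_i=f_i^{\,\kappa}.\]

\begin{lem}\label{lem:config}
For each $J\in\bN$ there are $n_0$, $\epsilon_1>0$ and $A_1\ge1$ such that the following hold whenever $n\ge n_0$, $\delta_n<\epsilon_1$ and $1\le i,j\le J$.
\begin{enumerate}
\item We have $\gamma(y')=z_n$ and $f_i(z_n)=z_n$.
\item The point $y_j$ is defined, and lies in the closed ball $D$ of radius $A_1\delta_n$ about $z_n$. The map $h_i$ is defined on $D$, and $\|h_i-\Id\|_{C^\beta}\le A_1$ there.
\item If $j\ne i$, then $h_i(y_j)=y_j$.
\item We have $\delta_{n+1}\le A_1|h_i(y_i)-y_i|$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $n_0\ge2$ so that $J\kappa\ell_n\le\ell_{n-1}/4$ for all $n\ge n_0$. Put $p_j=n-j\kappa\ell_n$ for $|j|\le J$. Within distance $\ell_{n-1}/4$ of $n-1$, the map $\gc$ is translation by $\ell_n$. Hence
\[g(p_j)=p_{j-1}\qquad(-J<j\le J).\]
For $j\ne0$ we have $\ell_n\le|p_j-n|\le1/4$, so $p_j$ lies outside every bump and is fixed by $\gc$. Also, $\gc^\kappa(p_0)=n+\kappa\ell_{n+1}$. It follows that $w_i$ fixes $p_j$ whenever $0\le j\le J$ and $j\ne i$, and that
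\begin{equation}\label{eq:next}
\gb g^i(p_i)=n+1,\qquad \gb g^i\big(w_i^\kappa(p_i)\big)=n+1+\kappa\ell_{n+1}.
\end{equation}

The point $y'$ lies over $p_{-1}$, and $z_n$ lies over $p_0=n$. So (1) holds, and $\gamma$ and $f_i$ cover $g^{-1}$ and $w_i$ from $n$ to $n$. The lengths of these words are bounded in terms of $J$ and $\kappa$. Thus the lifts are defined on balls of uniform radius, with uniform Lipschitz and $C^\beta$ bounds. By (1), any bounded number of iterates keeps a point at distance $O(\delta_n)$ from $z_n$ at distance $O(\delta_n)$ from $z_n$. For small $\epsilon_1$, all the iterates that we use are therefore defined, and (2) holds. The point $y_j$ belongs to $Z_n$ and lies over $p_j$.

Let $j\ne i$. The points $y_j,f_i(y_j),\ldots,f_i^F(y_j)$ all lie over $p_j$, so two of them coincide by (\ref{c:finite}). Since $f_i$ is injective, $y_j$ is periodic under $f_i$ with period at most $F$. This period divides $\kappa$, which proves (3).

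Finally, $y_i$ and $h_i(y_i)$ lie over $p_i$ and $w_i^\kappa(p_i)$, and the distance between them is $O(\delta_n)$. Part (4) follows from~\eqref{eq:next} and from~\eqref{eq:lip} with $w=\gb g^i$, after increasing $A_1$ and then decreasing $\epsilon_1$.
\end{proof}

\begin{proof}[Proof of the Cascade Lemma]
The word $\ga^{m_n}\gb^{-n}$ has length at most $2m_n$. It sends $n$ to $0$, and $n+\kappa\ell_n$ to $\kappa$. By~\eqref{eq:lip},
\[\Lambda^{2m_n}\delta_n\ge\min\{\epsilon,\rho(0,\kappa)\}>0.\]
This gives the upper bound on $\log(1/\delta_n)$.

For the lower bound, take $J$ from Lemma~\ref{lem:interp}, and then take $n_0,\epsilon_1,A_1$ from Lemma~\ref{lem:config}. Suppose that $n\ge n_0$ and $\delta_n<\epsilon_1$. Let $i$ be the index which Lemma~\ref{lem:interp} assigns to $y_1,\ldots,y_J\in D$. The map $h_i-\Id$ vanishes at $y_j$ for all $j\ne i$. Hence
\[\delta_{n+1}\le A_1|h_i(y_i)-y_i|\le A_0A_1^2(A_1\delta_n)^\beta\le A\,\delta_n^\beta,\]
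where $A\ge1$ is independent of $n$.

Put $d_n=A^{1/(\beta-1)}\delta_n$, so that this inequality reads $d_{n+1}\le d_n^\beta$. By Lemma~\ref{lem:seed}, there is $n_1\ge n_0$ with $\delta_{n_1}<\epsilon_1$ and $d_{n_1}\le1/2$. By induction, the sequence decreases from $n_1$ on, and
\[\delta_n\le d_n\le2^{-\beta^{\,n-n_1}}\qquad(n\ge n_1).\qedhere\]
\end{proof}

\subsection{The analytic case}
For analytic holonomy, a Noetherian argument takes the place of interpolation.

\begin{lem}\label{lem:analytic}
The foliation $\FF$ is not transversely analytic.
\end{lem}
\begin{proof}
Suppose that it is, and carry out the constructions above with a transversely analytic atlas. By Lemma~\ref{lem:seed}, we can let $n\to\infty$ along a sequence with $\delta_n\to0$. Passing to a subsequence, we may assume that $z_n$ converges to a point $z$, and that $\gamma$ and $f_1$ are restrictions of two analytic diffeomorphisms which do not depend on $n$. These are defined near $z$, and they fix $z$ by Lemma~\ref{lem:config} (1). Put $u=h_1-\Id$.

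The ring of germs of real analytic functions at $z$ is Noetherian. So for some $k\ge1$, the components of $u\circ\gamma^{-k}$ belong to the ideal generated by those of $u,u\circ\gamma^{-1},\ldots,u\circ\gamma^{-(k-1)}$. Composing with $\gamma^k$, we find that the components of $u$ belong to the ideal generated by those of $u\circ\gamma,\ldots,u\circ\gamma^k$. The corresponding identities hold on a fixed neighborhood of $z$.

Apply Lemma~\ref{lem:config} with $J=k+1$. For large $n$ in our sequence, the point $y_1$ lies in this neighborhood, and $u(\gamma^j(y_1))=u(y_{j+1})=0$ for $1\le j\le k$. Therefore $u(y_1)=0$. Part (4) of that lemma gives $\delta_{n+1}=0$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
\subsection{Proof of Theorem~\ref{thm:family}}
Let $B$ be as in Lemma~\ref{lem:base}, and let $\FF(\mm,S)$ be the suspension of the action of $\pi_1(B)=G$ from Section~\ref{ss:action}. This is a minimal foliation of a circle bundle over $B$. Since $G$ is free, the action lifts to the universal cover of the circle. Averaging the lifted local fiber coordinates by a smooth partition of unity on $B$ identifies the bundle with $B\times S^1$, with no loss of regularity. Lemma~\ref{lem:regular} now gives (\ref{p:reg}). In particular, the foliation is always $C^1$.

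Let $L(\mm,S)$ be the leaf corresponding to the orbit $\OO$ of $0$. Projection to $B$ makes it the cover $L_\OO$, and by compactness its leaf metric is bi-Lipschitz to the lifted metric. Thus (\ref{p:obs}) follows from the Cascade Lemma, and (\ref{p:an}) follows from Lemma~\ref{lem:analytic}.

For (\ref{p:count}), let $\phi\colon L_\OO\to L_{\OO'}$ be a homeomorphism. By Theorem~\ref{thm:novikov}, each $\phi\circ e_{p,s}$ is an $s$--edge. By Lemma~\ref{lem:recog}, sending $p$ to the point represented by $\phi\circ\sigma_p$ defines a $G$--equivariant map $\OO\to\OO'$. The same construction for $\phi^{-1}$ gives its inverse. So the homeomorphism type of $L(\mm,S)$ determines $\OO$ as an abstract $G$--set. The $G$--set and its point $0$ determine $S$, because
\[S=\{n\in\bN\mid\gd\,\gb^n(0)\ne\gb^n(0)\}.\]
As $\OO$ is countable, there are only countably many possibilities for $S$.\qed

\subsection{Choosing the scales}
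There is a continuum of universal sets: list all finite words one after another, and insert an arbitrary digit between consecutive words. By Theorem~\ref{thm:family} (\ref{p:count}), the Main Theorem will follow once we find one suitable sequence $\mm$ for each of its three sets. We take $m_1=1$ and
\[m_{n+1}=\lceil\alpha_nm_n\rceil+n+2,\]
where $\alpha_n\ge1$ is specified below. Every such sequence is admissible.

For the first set, let $\alpha_n=\alpha$. The foliation is $C^\alpha$ by (\ref{p:reg}). We have $m_n=O(n^2\alpha^n)$, so $m_n/\beta^n\to0$ for every $\beta>\alpha$. By (\ref{p:obs}), the leaf does not belong to $\LL^\beta$.

For the second set, let $\alpha>1$ and $\alpha_n=\alpha-(\alpha-1)/n$. By (\ref{p:reg}), the foliation is $C^\beta$ for all $1\le\beta<\alpha$. The numbers $v_n=m_n/\alpha^n$ satisfy
\[v_{n+1}\le\Big(1-\frac{\alpha-1}{\alpha n}\Big)v_n+\frac{n+3}{\alpha^{n+1}}.\]
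The last terms are summable, and every tail of the product of the factors in parentheses is zero. Hence $v_n\to0$, and by (\ref{p:obs}) the leaf does not belong to $\LL^\alpha$.

For the third set, let $\alpha_n=n$. The foliation is $C^\infty$ by (\ref{p:reg}), and the leaf does not belong to $\LL^{\mathrm{an}}$ by (\ref{p:an}). This proves the Main Theorem.\qed

\subsection{Foliated embeddings}
\begin{proof}[Proof of Corollary~\ref{cor:embed}]
Take $\FF(\mm,S)$ with $\alpha_n=\alpha$ as above. Suppose that $\Phi$ is a foliated embedding of it into a transversely $C^\beta$ foliation with $\beta>\alpha$. The image is compact, so $\Phi$ and $\Phi^{-1}$ are uniformly continuous for the ambient metrics, and $\Phi(L(\mm,S))$ is a relatively compact leaf.

A small leaf ball is sent by $\Phi$ to a connected subset of one leaf, of small ambient diameter. This subset lies in a chart. A leaf meets the chart in countably many plaques, so the subset lies in a single plaque and has small leaf diameter. The same reasoning applies to $\Phi^{-1}$. Thus $\Phi$ restricts to a uniform homeomorphism between the two leaves, contrary to Theorem~\ref{thm:family} (\ref{p:obs}).
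\end{proof}

\section{Further questions}
The Recognition Lemma is the only reason that our leaves have large dimension.

\begin{que}
Does the Main Theorem hold for surfaces? Does it hold for coarse quasi-isometry types?
\end{que}

The second part of the Main Theorem leaves out one endpoint.

\begin{que}
Is $\LL^\infty=\bigcap_{k\in\bN}\LL^k$?
\end{que}

Finally, one can forget the metric, as in~\cite{Menino}.

\begin{que}
Let $2\le\alpha<\beta$. Is there a leaf of a codimension one $C^\alpha$ foliation of a closed manifold which is not homeomorphic to any leaf of a codimension one $C^\beta$ foliation of a closed manifold?
\end{que}

\begin{thebibliography}{99}
\bibitem{AB} J. A. \'Alvarez L\'opez and R. Barral Lij\'o, \emph{Bounded geometry and leaves}, Math. Nachr. \textbf{290} (2017); see also \emph{Realization of manifolds as leaves using graph colorings}, arXiv:2002.08662.
\bibitem{AH} O. Attie and S. Hurder, \emph{Manifolds which cannot be leaves of foliations}, Topology \textbf{35} (1996).
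\bibitem{CaCo} A. Candel and L. Conlon, \emph{Foliations I}, Grad. Stud. Math. 23, Amer. Math. Soc., 2000.
\bibitem{CC87} J. Cantwell and L. Conlon, \emph{Every surface is a leaf}, Topology \textbf{26} (1987).
\bibitem{CC88} J. Cantwell and L. Conlon, \emph{Smoothability of proper foliations}, Ann. Inst. Fourier \textbf{38} (1988).
\bibitem{CH} A. Clark and S. Hurder, \emph{Embedding solenoids in foliations}, arXiv:0812.1085.
\bibitem{EN} M. Escayola and C.-F. Nyberg-Brodda, \emph{Finitely generated groups of diffeomorphisms with prescribed critical regularity in every dimension}, arXiv:2609.12919.
\bibitem{Ghys} \'E. Ghys, \emph{Une vari\'et\'e qui n'est pas une feuille}, Topology \textbf{24} (1985).
\bibitem{Hurder} S. Hurder, \emph{Lipshitz matchbox manifolds}, arXiv:1309.1512.
\bibitem{INTT} T. Inaba, T. Nishimori, M. Takamura and N. Tsuchiya, \emph{Open manifolds which are non-realizable as leaves}, Kodai Math. J. \textbf{8} (1985).
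\bibitem{Jan} T. Januszkiewicz, \emph{Characteristic invariants of noncompact Riemannian manifolds}, Topology \textbf{23} (1984).
\bibitem{KK} S. Kim and T. Koberda, \emph{Diffeomorphism groups of critical regularity}, Invent. Math. \textbf{221} (2020); arXiv:1711.05589.
\bibitem{KS} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.
\bibitem{MW} K. Mann and M. Wolff, \emph{Reconstructing maps out of groups}, arXiv:1907.03024.
\bibitem{Menino} C. Meni\~no Cot\'on, \emph{Nonperiodic leaves of codimension one foliations}, arXiv:2404.10485.
\bibitem{Novikov} S. P. Novikov, \emph{Topological invariance of rational classes of Pontrjagin}, Dokl. Akad. Nauk SSSR \textbf{163} (1965).
\bibitem{PS} A. Phillips and D. Sullivan, \emph{Geometry of leaves}, Topology \textbf{20} (1981).
\bibitem{Schweitzer} P. A. Schweitzer, \emph{Riemannian manifolds not quasi-isometric to leaves in codimension one foliations}, Ann. Inst. Fourier \textbf{61} (2011), 1599--1631.
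\bibitem{Sondow} J. Sondow, \emph{When is a manifold a leaf of some foliation?}, Bull. Amer. Math. Soc. \textbf{81} (1975).
\bibitem{Sullivan} D. Sullivan, \emph{Inside and outside manifolds}, Proc. Internat. Congress of Mathematicians (Vancouver, 1974), Vol. 1, 1975.
\bibitem{Tsuboi} T. Tsuboi, \emph{Examples of nonsmoothable actions on the interval}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{34} (1987).
\bibitem{Zeghib} A. Zeghib, \emph{An example of a $2$-dimensional no leaf}, Geometric study of foliations (Tokyo, 1993), World Scientific, 1994.
\end{thebibliography}

\end{document}
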